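\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{rmk}[teo]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}
\title{Random walk on random walks in the plane:\\ breakdown of linear response and exact superdiffusivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a walker on $\Z^2$ which is pushed to the right by the particles of a Poisson system of independent random walks and pulled to the left at a constant rate. For weak pushes and high density we determine its behaviour at and near a density $\rho_c$ where the speed vanishes. Linear response fails: the speed at density $\rho_c+h$ is asymptotic to an explicit constant times $h(\log\log\frac1{|h|})^{3/4}(\log\frac1{|h|})^{-1/2}$. At $\rho_c$ the horizontal variance is $t(\log\log t-\frac32\log\log\log t+C+o(1))$, and the anisotropically rescaled walk converges to Brownian motion.
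\end{abstract}

\section{Introduction: model and results}

We study a continuous-time version of the \emph{random walk on random walks} (RWRW). The environment $\eta_t(x)$ counts the particles at $x\in\Z^2$ in a system of independent walks, which jump to each neighbour at rate $1/2$ and start from i.i.d.\ Poisson$(\rho)$ occupation numbers. A walker $X=(X^1,X^2)$ starts at the origin. It jumps to each neighbour at rate $1/2$ and makes additional jumps by $-e_1$ at rate $b$. Moreover, each particle at its site \emph{kicks} it by $+e_1$ at rate $\ep$. Thus
\begin{equation}\label{model}
X_t=W_t+N_te_1,\qquad N\text{ has intensity }\ep\,\eta_t(X_t),
\end{equation}
where $W$ is a homogeneous random walk independent of $\eta$. The particles do not feel the walker. We write $\P$ for the annealed law.
\smallskip

Since particles are conserved, the environment mixes slowly. Limit theorems for RWRW have been obtained in situations where the walker escapes from the particles it has met. At high density and with a drift, this is done in \cite{HKS14,HHSST15,BHSST19}. Bethuelsen and V\"ollering \cite{BV24} use transience instead, and prove a law of large numbers for $d\ge5$ and a diffusive invariance principle for $d\ge9$, at all densities. They point out that anomalous behaviour is predicted in low dimensions and that $d\le2$ calls for new methods.

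A walker with zero speed in $d\le2$ has no such escape. Two questions arise: how does the speed behave near a density where it vanishes, and is the walk diffusive at that density? For $d=1$ they are posed in \cite[Sect.~1.2]{CKR24}. Simulations and heuristics can be found in \cite{AT12,H18,HS20}; in particular, Huveneers \cite{H18} argues against linear response. We answer both questions in the plane, for the model \eqref{model} with small fixed $\ep$.

Logarithmic superdiffusivity is known for diffusions in critically correlated incompressible drifts \cite{TV12,CHT22,CMOW22,ABK24}, including time-dependent ones \cite{FW22}. There the law of the environment remains stationary when seen from the particle. Our drift is compressible, no invariant measure is available, and the coupling to the environment is itself renormalized.
\medskip

The answer can be guessed by second order perturbation theory, in the manner of \cite{BG90}. Suppose that on the time scale $e^\ell$ the walker is a Brownian motion with covariance ${\rm diag}(\Sigma,1)$, which acquires the drift $\ep\mu he_1$ in a region of excess density $h$. For $\ep\rho=1$, the density fluctuations on this scale lead to
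\begin{equation}\label{ansatz}
\frac{d\Sigma}{d\ell}=2g,\qquad \frac{d\mu}{d\ell}=-g\mu,\qquad g=\frac{\ep\mu^2}{2\sqrt2\,\pi(1+\Sigma)^{3/2}}.
\end{equation}
The quantity $\Sigma+\log\mu^2$ is conserved, and $\mu^2$ decays roughly as $1/\ell$. So the response vanishes and $\Sigma\sim\log\ell$. We prove that \eqref{ansatz} is correct up to integrable errors.

In the three statements below, $\ep\le\ep_0$ is fixed, where $\ep_0>0$ is an absolute constant, and $\rho_c:=1/\ep$.

\begin{prop}\label{P:speed}
For $\rho\in[\rho_c/2,2\rho_c]$ and $b\in[0,2]$ there is $v(\rho,b)\in\R$ such that $X_t/t\to v(\rho,b)e_1$ a.s.\ and in $L^2$. There is $b\in(0,2)$ with $v(\rho_c,b)=0$.
\end{prop}

\begin{teo}\label{T:response}
Let $b\in[0,2]$ be such that $v(\rho_c,b)=0$. As $h\to0$,
\begin{equation}\label{response}
v(\rho_c+h,b)\sim\Big(\frac{\pi}{\sqrt2\,\rho_c}\Big)^{1/2}\,
\frac{\big(\log\log(1/|h|)\big)^{3/4}}{\big(\log(1/|h|)\big)^{1/2}}\;h .
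\end{equation}
\end{teo}

The speed therefore changes sign at $\rho_c$ and is differentiable there, with derivative zero. The loss of response is accompanied by a diverging diffusivity.

\begin{teo}\label{T:fluct}
Let $\rho=\rho_c$ and let $b\in[0,2]$ be such that $v(\rho_c,b)=0$. There is $C_*\in\R$ such that, as $t\to\infty$,
\begin{equation}\label{variance}
\frac1t\Var X^1_t=\log\log t-\frac32\log\log\log t+C_*+o(1).
\end{equation}
Moreover, as $n\to\infty$, the process $\big(X^1_{nt}/\sqrt{n\log\log n},\,X^2_{nt}/\sqrt n\big)_{0\le t\le1}$ converges in law to a standard planar Brownian motion.
\end{teo}

\begin{rmk}\rm
1.\ The results are perturbative in $\ep$ and concern the jump rule \eqref{model}. We make no claim about other rules or about $d=1$.

\noindent 2.\ Several ingredients have precedents. A decomposition of the conditioned environment into a Poisson field and independent anchored particles appears in \cite{BV24}. Comparison with a resampled environment is used in \cite{CKR24}. Lemma~\ref{L:couple} is a block coupling of the kind used for chains with infinite memory \cite{JOP12}, and the recursion in Lemma~\ref{L:moments} follows an idea of Ibragimov \cite{I62}. Tracking a diffusivity scale by scale is the strategy of \cite{CMOW22,ABK24}.
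\end{rmk}

Section~\ref{S:poisson} describes the environment given the kicks and introduces a restarted process. Section~\ref{S:memory} proves loss of memory, moment bounds and the existence of the speed. Section~\ref{S:depletion} shows that the dependence on the past weakens on large scales, and Section~\ref{S:restart} computes its leading term. The theorems are proved in Section~\ref{S:flow}. The appendix contains estimates for killed random walks and for martingales.

\section{The Poisson system conditioned on the kicks}\label{S:poisson}

Our main tool is a filtration in which the conditional law of the environment is explicit. Put $\kappa:=\ep\rho\in[1/2,2]$. Constants $c,C$ do not depend on $\ep,\kappa,b$. Every statement is for sufficiently small $\ep$, where the threshold and the constants may depend on the moment exponent $p\ge16$.

We write $|\cdot|_p$ for the norm of $\ell^p(\Z^2)$, $\|\cdot\|_p$ for the $L^p$ norm, and $\jb t:=1+t$. The particles have generator $\mathcal L$, semigroup $P_t$ and transition kernel $p_t$. Left limits are understood in stochastic integrals.

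For a given path $X$ and a particle trajectory $S$ started at $y$, let
\[
K_{s,t}(y,x):=E_y\Big[e^{-\ep\int_s^t\one\{S_{u-s}=X_u\}du};\,S_{t-s}=x\Big],\qquad
K_{s,t}h(x):=\sum_yh(y)K_{s,t}(y,x).
\]
Put $\theta^m_t:=K_{m,t}1\le1$ and $\bar\theta^m_t:=\theta^m_t(X_t)$.

The \emph{record} on $(m,t]$ consists of the increments of $W$, the times of the kicks, and the partition of these kicks according to which of them come from the same particle. Let $\F_t$ be generated by the record on $(0,t]$, and let $\|\cdot\|_{p,m}$ denote the $L^p$ norm given $\F_m$. For a particle $i$ which has kicked by time $t$, let $t_i$ and $x_i$ be the time and site of its latest kick. Let $\pi_{i,t}$ be the probability measure proportional to $K_{t_i,t}(x_i,\cdot)$.

\begin{lem}\label{L:filter}
Given $\F_t$, the particles which have not kicked form a Poisson field with intensity $\rho\theta^0_t$. The others are independent of this field and of each other, with laws $\pi_{i,t}$.
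\end{lem}

\begin{proof}
Given the trajectories, the likelihood of a record is a sum over assignments of distinct particles to the blocks of the partition. In each term, every trajectory $S$ carries the factor $\exp(-\ep\int_0^t\one\{S_u=X_u\}du)$, and an assigned one also carries $\ep\one\{S_u=X_{u-}\}$ for each of its kicks. The claim follows from the multivariate Mecke formula and the Markov property at the times $t_i$.
\end{proof}

Thus the kicks $N^i$ of particle $i$ have intensity $\ep\pi_{i,t}(X_t)$; write $\tilde N^i$ for the compensated process. New particles kick at rate $\kappa\bar\theta^0_t\le2$, so there is no explosion and $N_t$ has all moments. Define
\[
D_t:=\ep\,\E[\eta_t\mid\F_t]-\kappa,\qquad
U^m_t:=\ep\sum_{i:\,t_i\le m}\pi_{i,t}-\kappa(\theta^m_t-\theta^0_t),\qquad
f^m_t:=|U^m_t/\theta^m_t|_\infty .
\]
Then $D_0=0$, $U^0\equiv0$ and $U^m_m=D_m$. Differentiating the definition of $\pi_{i,t}$ gives
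\begin{align}
dD_t&=\mathcal LD_t\,dt+\ep\one_{X_t}dM_t+\ep\sum_i(\one_{X_t}-\pi_{i,t})\,d\tilde N^i_t,\label{eqD}\\
dU^m_t&=(\mathcal L-\ep\one_{X_t})U^m_t\,dt-\ep\sum_{i:\,t_i\le m}\pi_{i,t}\,d\tilde N^i_t.\label{eqU}
\end{align}
Here $M:=M^0$, where $M^m_t:=Z^m_t-\kappa\int_m^t\bar\theta^m_sds$ and $Z^m_t$ is the number of distinct particles which kick during $(m,t]$. The intensities of $N$ and $Z^m$ are
\[
\Lambda_t=\kappa+D_t(X_t),\qquad
\Lambda^m_t=\kappa\bar\theta^m_t(1+\varphi^m_t),\qquad\text{where }\varphi^m_t:=\frac{U^m_t(X_t)}{\kappa\bar\theta^m_t},\quad|\varphi^m_t|\le2f^m_t.
\]

The \emph{restarted law} $\P^m$ is obtained by multiplying the intensity of every kick counted by $Z^m$ by $r^m_t:=1/(1+\varphi^m_t)$. It is equivalent to $\P$ on each $\F_t$ and equal to $\P$ on $\F_m$. Under $\P^m$, the intensities of the record after time $m$ are the same functionals of that record as for a process started at time $0$. Hence
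\begin{equation}\label{restart}
\text{under $\P^m$, the record after $m$ is an independent copy of the record under $\P$.}
\end{equation}

The influence of the past up to the time scale $T\ge1$ is measured by
\[
B_T(m):=T^{-\gamma}\sup_{0\le u\le T}\jb u^{1/2+\gamma}|P_uD_m|_\infty,\qquad\gamma:=1/40.
\]
We state three lemmas and then prove them.

\begin{lem}\label{L:split}
Work under $\P$ or $\P^m$, and let $t=m+u$. Let $\varrho_s$ be the intensity of kicks by particles with $t_i\le m$. Suppose that
\[
1+\Big\|\int_J\varrho_sds\Big\|_{p/2,m}\le A\jb u^{3/4}\jb{|J|}^{1/4}\quad\text{for all intervals }J\subset[m,t].
\]
Then $U^m=U'+U''+U'''$, where $U'_t=K_{m,t}D_m$ and
\[
\Big|\frac{U'_t}{\theta^m_t}\Big|_\infty\le\frac Cu\int_0^u|P_sD_m|_\infty ds,\quad
\Big\|\Big|\frac{U''_t}{\theta^m_t}\Big|_\infty\Big\|_{p,m}\le C\ep\sqrt{\frac A{\jb u}},\quad
\Big|\frac{U'''_t}{\theta^m_t}\Big|_\infty\le\frac{C\ep}{\jb u}\int_m^t\bar\theta^m_sf^m_sds.
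\]
Under $\P$ we have $U'''=0$. The same holds with unconditional norms.
\end{lem}

\begin{lem}\label{L:crude}
Let $\psi(t):=B_T(m)T^\gamma\jb t^{-1/2-\gamma}$. For $0\le t\le T$ and $1\le\tau\le T$,
\begin{align}
\|\Lambda_{m+t}\|_{p,m}&\le C(1+\psi(t)),\qquad
\|B_\tau(m+t)\|_{p,m}\le C\big(\sqrt\tau\,\psi(t+\tau)+\ep\big),\label{condB}\\
\|f^m_{m+t}\|_{p,m}&\le C\big(\psi(t)+\ep\jb t^{-1/2}\big).\label{condf}
\end{align}
In particular, since $D_0=0$, for all $m,t\ge0$ and $T\ge1$,
\begin{equation}\label{crude}
\big\||D_m|_\infty\big\|_p+\|B_T(m)\|_p\le C\ep,\qquad\|f^m_{m+t}\|_p\le C\ep\jb t^{-1/2}.
\end{equation}
The bounds on $f^m$ also hold under $\P^m$.
\end{lem}

\begin{lem}\label{L:r}
We have $r^m_t\le\jb t^{C\ep}$, and $\|r^m_t\|_p\le C$ under $\P^m$.
\end{lem}

\noindent{\bf Proof of Lemma~\ref{L:split}.}
Shift time so that $m=0$ and $t=u$, keeping the superscript $m$. By \eqref{K2}, for $t_i\le0\le s\le t$,
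\begin{equation}\label{pibound}
K_{s,t}\pi_{i,s}\le C\theta^m_t/\jb t.
\end{equation}
Write the last term of \eqref{eqU} as $d\Xi_s+h_sds$, where $\Xi$ is a martingale for the law under consideration. Under $\P$ we have $h=0$. Under $\P^m$,
\[
h_s=\ep U^m_s(X_s)\sum_{i:\,t_i\le m}\frac{\ep\pi_{i,s}(X_s)}{\Lambda^m_s}\,\pi_{i,s},
\]
and the coefficients in the sum add up to at most one. Define, path by path, $U''_t:=\int_0^tK_{s,t}d\Xi_s$ and $U'''_t:=\int_0^tK_{s,t}h_sds$. The bound on $U'''$ follows from \eqref{pibound}.

Consider an input to \eqref{eqU} supported in a time interval $J=[t'',t']\subset[0,t]$, and let $\Gamma_s$ be its evolution without killing. By Duhamel's formula, its evolution with killing equals $K_{t',t}\Gamma_{t'}-\ep\int_J\Gamma_s(X_s)K_{s,t}(X_s,\cdot)ds$ at time $t$. By \eqref{K1} and \eqref{K2}, this is bounded in modulus by
\begin{equation}\label{duhamel}
C\theta^m_t\Big(\frac{\jb t}{\jb{t-t'}}\Big)^{C\ep}\Big(|\Gamma_{t'}|_\infty+\frac1{\jb{t-t'}}\int_J|\Gamma_s|_\infty ds\Big).
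\end{equation}
Taking $J=[0,t/2]$ and $\Gamma_s=P_sD_m$ gives the bound on $U'$.

For $U''$, cut $[0,t]$ into $[0,t/2],[t/2,3t/4],\dots$, and stop when the remaining interval has length at most one. For each such $J$ we have $\Gamma_s=\int_{t''}^sP_{s-s'}d\Xi_{s'}$. Split this integral according to $s-s'\in[0,1]$ or $s-s'\in[\sigma/2,\sigma]$ with $\sigma=2,4,\dots$ By \eqref{pibound}, the jumps $\ep P_{s-s'-\sigma/4}\pi_{i,s'}$ have $\ell^1$ norm $\ep$ and $\ell^\infty$ norm at most $C\ep/\jb s$. So \eqref{mart1} bounds the $L^p$ norm of the supremum of the piece with lag $\sigma$ by
\[
C\sigma^{-1/p}\ep\jb s^{-1+1/p}A^{1/2}\jb t^{3/8}\sigma^{1/8}.
\]
The first piece obeys the same bound with $\sigma=1$. Summing over $\sigma$ and using $p\ge16$,
\[
\big\||\Gamma_s|_\infty\big\|_{p,m}\le C\ep\sqrt{\frac A{\jb t}}\Big(\frac{\jb t}{\jb s}\Big)^{7/8}\Big(\frac{\jb{s-t''}}{\jb s}\Big)^{1/16}.
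\]
Insert this in \eqref{duhamel}. The sum over $J$ is geometric, because $C\ep<1/32$. \qed
\medskip

\noindent{\bf Proof of Lemma~\ref{L:crude}.}
Note that $|P_sD_m|_\infty\le C\psi(s)$ for $s\le2T$. Let $Q\ge1$ be the smallest number such that $\|\Lambda_{m+s}\|_{p,m}\le Q(1+\psi(s))$ for $s\le T$. It is finite since $\Lambda_t\le2+\ep N_t$.

Let $u\le T$. By \eqref{eqD}, $P_u(D_{m+t}-P_tD_m)$ is a stochastic convolution, whose jumps have $\ell^1$ norm at most $2\ep$ and total rate $\Lambda$. Split it according to the time lag: $[0,\jb u]$, and $[\sigma/2,\sigma]$ with $\sigma=2^j\jb u$. Over each piece, $1+\psi$ has integral at most $C\sigma(1+\psi(t+u))$, where $\sigma=\jb u$ for the first piece. Hence \eqref{mart2} gives
\begin{equation}\label{Dnoise}
\big\||P_u(D_{m+t}-P_tD_m)|_\infty\big\|_{p,m}\le C\ep\,Q^{1/2}\jb u^{-1/2}(1+\psi(t+u))^{1/2}.
\end{equation}
Taking $u=0$ yields $Q\le C+CQ^{1/2}$, so $Q\le C$.

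Put $y:=\sqrt\tau\psi(t+\tau)$. For $u\le\tau$ we have $\psi(t+u)\le Cy\tau^\gamma\jb u^{-1/2-\gamma}$. Thus $P_tD_m$ contributes at most $Cy$ to $B_\tau(m+t)$. Since $|P_uh|_\infty$ decreases in $u$, the remainder is controlled by summing \eqref{Dnoise} over $u=0,1,2,4,\dots\le\tau$. It contributes at most $C\ep(1+\sqrt y)$. This proves \eqref{condB}.

Under $\P$ we have $\varrho\le\Lambda$, so Lemma~\ref{L:split} applies with $A=C(1+\psi(t))$ and gives \eqref{condf}. Under $\P^m$ we have $\varrho\le2$, so $A=C$. The function $F(t):=\|f^m_{m+t}\|_{p,m}$ is locally bounded by \eqref{K1}, and
\[
F(t)\le C\big(\psi(t)+\ep\jb t^{-1/2}\big)+C\ep\jb t^{-1}\int_0^tF(s)ds.
\]
Divide by $\psi(t)+\ep\jb t^{-1/2}$ and take the supremum over $t\le T$. For small $\ep$ the last term is absorbed. \qed
\medskip

\noindent{\bf Proof of Lemma~\ref{L:r}.}
The first bound follows from $\Lambda^m_t\ge\kappa\bar\theta^0_t$ and \eqref{K1}. Let $y\ge1$, $u:=y\jb{t-m}$ and $m':=(m-u)^+$. Apply $K_{m,t}$ to the inequality
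\[
\kappa\theta^0_m+\ep\sum_{i:\,t_i\le m'}\pi_{i,m}\ge(\kappa-f^{m'}_m)\theta^{m'}_m.
\]
If $i$ does not kick in $(m,t]$, then $K_{m,t}\pi_{i,m}\le\pi_{i,t}$. There are at most $Z^m_t$ other indices, and for each of them $K_{m,t}\pi_{i,m}\le C\theta^{m'}_t/u$. Hence
\[
\Lambda^m_t\ge\big(\kappa-f^{m'}_m-C\ep Z^m_t/u\big)\bar\theta^{m'}_t.
\]
By \eqref{crude} and $\E^mZ^m_t\le2(t-m)$, the bracket is at least $1/4$ with probability at least $1-C/y$. In that case $r^m_t\le Cy^{C\ep}$ by \eqref{K1}. For small $\ep$ this gives the moment bound. \qed

\section{Loss of memory and the law of large numbers}\label{S:memory}

By \eqref{crude}, a restart costs relative entropy $O(\ep^2)$ per dyadic time scale. This bound is not summable, but it is small enough for a coupling with repeated attempts.

\subsection{Coupling of two records}

Take two copies of the process, conditioned on their records up to times $m$ and $m'$. We say that they \emph{agree on $[s,t]$} if their records on $(m+s,m+t]$ and $(m'+s,m'+t]$ coincide up to the time shift. Agreement passes to subintervals.

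Suppose that the copies have been coupled up to time $s$ and agree on $[s_0,s]$. Under the laws restarted at $m+s_0$ and $m'+s_0$, the two continuations of this common record have the same distribution. The relative entropy rate of $\P$ with respect to $\P^m$ is at most $\kappa\bar\theta^m(\varphi^m)^2$. By Pinsker's inequality, the agreement can therefore be extended to $[s_0,t]$, and the probability that this extension fails is at most
\begin{equation}\label{pinsker}
\Big(\E\Big[\int_{m+s}^{m+t}\bar\theta^{m+s_0}_u(f^{m+s_0}_u)^2du\,\Big|\,\F_m\Big]\Big)^{1/2}+\text{the same term for the second copy}.
\end{equation}
If $t\le T$, $s-s_0\ge T/(2k)$ and both copies start with $B_T\le\beta$, then by Lemma~\ref{L:crude}
\begin{equation}\label{cost}
\eqref{pinsker}\le Ck^\gamma(\beta+\ep).
\end{equation}
The same bound holds if $s=s_0=0$ and $t\le T\le k$.

\begin{lem}\label{L:couple}
For $\delta\in(0,1/2]$ there is $\beta=\beta(\delta)>0$ such that the following holds for $\ep\le\ep(\delta)$ and all $T\ge1$. Two copies which start with $B_T\le\beta$ can be coupled to agree on $[T/2,T]$ with probability at least $1-\delta$.
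\end{lem}

\begin{proof}
We choose $k\ge8$ large, then $\beta$ small, then $\ep$ small. For $T\le k$ the claim follows from \eqref{cost}. Let $T>k$ and assume the claim for $\tau=T/k$.

Attempt the coupling at scale $\tau$ from time $T/4$ and, if it fails, again from time $T/4+\tau$. By \eqref{condB}, at either time and for either copy, $B_\tau>\beta$ has probability at most $C(k^{-1/2}+\ep/\beta)\le\delta/16$. So there is no success with probability at most $\delta^2+\delta/4$. After a success, extend the agreement to time $T$. By \eqref{cost}, this fails with probability at most $Ck^\gamma(\beta+\ep)\le\delta/4$. The total is at most $\delta$.
\end{proof}

We have $B_{\delta\tau}\le\delta^{-\gamma}B_\tau$, and $B_\tau(0)=0$. Lemma~\ref{L:couple} at scale $\delta\tau$ and \eqref{cost} thus give $\beta_1=\beta_1(\delta)\le1$ such that, for $\tau\ge1/\delta$,
\begin{equation}\label{fresh}
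\begin{gathered}
\text{on $\{B_\tau(m)\le\beta_1\}$, the process after $m$ can be coupled to agree on $[\delta\tau,\tau]$}\\
\text{with a copy started at time $0$, with probability at least $1-2\delta$.}
\end{gathered}
\end{equation}

\subsection{Moment bounds}

For $|w|\le5$ let $Y_t:=X^1_t-wt$ and
\[
Y^*(m,T):=\sup_{u\le T}|Y_{m+u}-Y_m|,\qquad\sigma_w(T):=\sup_{1\le u\le T}(T/u)^{1/3}\|Y_u\|_2.
\]
Put $a(t):=\E X^1_t$. The process $X^1_t-(\kappa-b)t-\int_0^tD_s(X_s)ds$ is a martingale. So \eqref{crude} gives $|a(t)|\le3t$ and, for $u\le1$,
\begin{equation}\label{initial}
a(u)=(\kappa-b)u+O(\ep),\quad\Var X^1_u=(1+b+\kappa)u+O(\ep),\quad\E[X^1_uM_u]=\kappa u+O(\ep).
\end{equation}
In particular $\sigma_w(T)\ge T^{1/3}$.

\begin{lem}\label{L:moments}
For all $m\ge0$ and $T\ge1$, $\|Y^*(m,T)\|_p\le C\sigma_w(T)$.
\end{lem}

\begin{proof}
Let $k$ be a large integer, $\delta:=k^{-3}$, and $\Phi(B):=1+(B/\beta_1(\delta))^3$. Let $G(T)$ be the smallest constant such that
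\[
\|Y^*(m,T)\|_{p,m}\le G(T)\Phi(B_T(m))\quad\text{a.s.\ for every }m.
\]
By \eqref{condB}, $G$ is bounded on bounded intervals, uniformly in $\ep$. Put $G^*(T):=\sup_{1\le u\le T}(T/u)^{1/3}G(u)$.

Let $\tau\ge1/\delta$ and $m_i:=m+i\tau$ for $0\le i<k$. Call $i$ \emph{good} if $B_\tau(m_i)\le\beta_1$. In what follows $C$ does not depend on $k$. If $k(\ep/\beta_1)^3\le1$, then \eqref{condB} with exponent $3p$ gives
\[
\sum_i\big\|(B_\tau(m_i)/\beta_1)^3\big\|_{p,m}\le Ck^{3\gamma}\Phi(B_{k\tau}(m)).
\]
So the sum of $Y^*(m_i,\tau)$ over the indices which are not good has norm at most $Ck^{3\gamma}G(\tau)\Phi(B_{k\tau}(m))$.

For good $i$ we have $\|Y^*(m_i,\tau)\|_{p,m_i}\le2G(\tau)$, and
\[
\|Y^*(m_i,\delta\tau)\|_{p,m_i}\le2\delta^{-3\gamma}G(\delta\tau)\le2\delta^{1/4}G^*(\tau).
\]
The same bounds hold for a copy started at time $0$. By \eqref{fresh} and H\"older's inequality,
\[
\|Y_{m_i+\tau}-Y_{m_i}\|_{2,m_i}\le\sigma_w(\tau)+C\delta^{1/4}G^*(\tau).
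\]
The maximum of $Y^*(m_i,\tau)$ over good $i$ has norm at most $2k^{1/p}G(\tau)$. Apply \eqref{burk} to the sum of $|Y_{m_i+\tau}-Y_{m_i}|$ over good $i$. Since $k\delta^{1/4}=k^{1/4}$, we obtain
\[
G(k\tau)\le Ck\sigma_w(\tau)+Ck^{1/4}G^*(\tau).
\]
Fix $k$ with $Ck^{1/4}\le k^{1/3}/2$. Then $G^*(T)\le C'\sigma_w(T)+G^*(T)/2$ for all $T\ge1$. Finally, $\|\Phi(B_T(m))\|_p\le2$ by \eqref{crude}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:speed} (existence of the speed)}

Take $w=a(t)/t$ and write $S(t):=\sigma_w(t)$. Let $t\ge t_0$, a large absolute constant. By \eqref{fresh}, \eqref{crude} and Lemma~\ref{L:moments}, there is a copy $Y'$ of $Y$, independent of $\F_t$, such that
\[
\|Y_{t+u}-Y_t-Y'_u\|_2\le C\delta^{1/4}S(t)\le S(t)/50\qquad(u\le t),
\]
where $\delta$ is a small absolute constant. Since $\E Y_t=0$, we get $|a(2t)-2a(t)|\le S(t)/50$ and $\|Y_{t+u}\|_2\le(\sqrt2+\frac1{50})S(t)$. Therefore
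\[
S(2t)\le\big(2^{1/3}(\sqrt2+\tfrac1{50})+\tfrac1{50}\big)S(t)\le1.9\,S(t).
\]
It follows that $a(2^jt)/(2^jt)$ has a limit $v$, with
\begin{equation}\label{vbound}
|a(t)-vt|\le S(t)\qquad(t\ge t_0),
\end{equation}
and that $\sigma_v(2^jt)\le2\cdot1.9^jS(t)$. Lemma~\ref{L:moments} and the Borel--Cantelli lemma give $X^1_u/u\to v$ a.s.\ and in $L^2$. In particular $v$ does not depend on $t$. The coordinate $X^2$ is a simple random walk. \qed

\section{Depletion of new particles}\label{S:depletion}

The bounds so far hold along any path. A nearly diffusive walker, however, keeps meeting the same particles. New ones then kick at a rate of order $1/\log t$, and the dependence on the past decreases accordingly. This negative feedback will make our errors summable over scales.

For a time horizon $n\ge1$, put
\[
\la=\la_n:=\frac1{\ep^{-1}+\log n},\qquad\alpha:=\frac\la\ep,\qquad\nu:=\sqrt{\alpha n}.
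\]
In this section and the next we assume
\begin{equation}\label{H}
\E(X^1_u)^2\le u\log^3(1/\la_n)\qquad(1\le u\le n).
\end{equation}
We write $Y\prec y$, or $Y=O_\prec(y)$, if for all $p$ and $\iota>0$ we have $\|Y\|_p\le\la^{-\iota}y$ whenever $\ep\le\ep(p,\iota)$. The bound is required to be uniform in $\kappa,b,n$ subject to \eqref{H}, and in all time parameters, which range over $[0,n]$. Only finitely many pairs $(p,\iota)$ are used in the end, and they determine $\ep_0$.

We call $n$ \emph{large} if $n\ge\la^{-1000}$. The large $n$ form a half-line $[n_0,\infty)$ with $n_0\le\ep^{-2000}$.

By Lemma~\ref{L:moments}, the diameter of $X$ over a time interval of length $u\ge1$ is $O_\prec(\sqrt u)$. For $I=[s,t]$ let
\[
\capa I:=\int_I\bar\theta^s_u\,du=\ep^{-1}|1-\theta^s_t|_1.
\]
This is subadditive in $I$. By \eqref{restart}, the bounds on diameters and capacities in this section therefore also hold under $\P^m$.

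\begin{lem}\label{L:cap}
If $|I|=u\ge1$, then $\capa I\prec u/(1+\ep\log u)$.
\end{lem}

H\"older's inequality with a large exponent, together with $\bar\theta\le1$, extends this as follows. If $m\le\inf I$ and $Y_s\prec y$ for $s\in I$, then
\begin{equation}\label{holder}
\int_I\bar\theta^m_sY_s\,ds\prec\frac{y|I|}{1+\ep\log|I|}.
\end{equation}
The right side is of order $y\alpha|I|$ when $|I|\ge n^{1/9}$. In particular $Z^0_t\prec\nu^2$ and $M_t\prec\nu$.

\begin{lem}\label{L:fine}
Let $n$ be large.
\begin{itemize}
\item[\rm(i)] For $t-s\ge\la^3n$, under $\P$ and $\P^m$, $\;|1-\theta^0_t/\theta^s_t|_\infty\prec\la$.
\item[\rm(ii)] For $u\ge n^{1/4}$, $\;B_u(m)\prec\sqrt{\ep\la}$, and $f^m_{m+u}\prec\sqrt{\ep\la/u}$ under $\P^m$.
\item[\rm(iii)] For $u=t-m\ge\la^{1/3}n$, under $\P^m$,
\[
\Big|\frac{U^m_t}{\theta^m_t}-P_uD_m\Big|_\infty+\Big|P_uD_m-\ep\int_0^mp_{t-s}(\cdot-X_s)\,dM_s\Big|_\infty\prec\la^{1/6}\sqrt{\ep\la/u}.
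\]
\end{itemize}
\end{lem}

The effective parameters on the scale $n$ are defined by
\begin{equation}\label{effective}
\bar v:=\frac2{n^2}\int_0^na(u)du,\quad\omega:=\sqrt n\,\bar v,\quad
\Sigma:=\frac2{n^2}\int_0^n\Var X^1_u\,du,\quad\mu:=\partial_\kappa\bar v.
\end{equation}
Only the intensity of $Z^0$ depends on $\kappa$. So changing $\kappa$ to $\kappa+h$ multiplies the law on $\F_t$ by
\begin{equation}\label{likelihood}
(1+h/\kappa)^{Z^0_t}\exp(-h\capa[0,t]).
\end{equation}
In particular $\kappa\,\partial_\kappa a(t)=\E[X^1_tM_t]$. Thus $\omega,\Sigma\prec1$ and $\mu\prec\sqrt\alpha$.

Let $(\hat X,\hat M)$ be the Brownian motion in $\R^3$ whose mean and covariance per unit time are obtained by applying $\frac2{n^2}\int_0^n\cdot\,du$ to those of $(X_u,M_u)$. Then $\hat X^1$ has drift $\bar v$ and variance $\Sigma$, and its covariance with the centred process $\hat M$ is $\kappa\mu$. By reflection symmetry, $\hat X^2$ is an independent standard Brownian motion. Put $V:=(X/\sqrt n,M/\nu)$ and $\hat V:=(\hat X/\sqrt n,\hat M/\nu)$.

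\begin{lem}\label{L:gauss}
Let $n$ be large.
\begin{itemize}
\item[\rm(i)] For $s\le t$, $V_t-V_s$ is within $L^2$ distance $\la^{1/5}$ of a copy of $V_{t-s}$ independent of $\F_s$.
\item[\rm(ii)] There is an absolute $c_0\in(0,1)$ such that for any $j$ times $t_1,\dots,t_j$ there is a coupling with $\|V_{t_i}-\hat V_{t_i}\|_2\le j\la^{c_0}$ for all $i$.
\end{itemize}
\end{lem}

\noindent{\bf Proof of Lemma~\ref{L:cap}.}
Let $\theta_s:=\bar\theta^{\inf I}_s\one_I(s)$. Duhamel's formula gives $\ep\int_{s<t}\theta_sp_{t-s}(X_t-X_s)ds=1-\theta_t\le1$ for $t\in I$. Hence
\[
\mathcal I:=\iint_{s<t}\theta_s\theta_t\,p_{t-s}(X_t-X_s)\,ds\,dt\le\ep^{-1}\capa I.
\]
Let $\Omega(\xi):=2-\cos\xi_1-\cos\xi_2$ and $h_t(\xi):=\int_{-\infty}^t\theta_se^{i\xi\cdot X_s-\Omega(\xi)(t-s)}ds$. By Fourier inversion,
\[
\mathcal I=(2\pi)^{-2}\int_{[-\pi,\pi]^2}\Omega(\xi)\int_\R|h_t(\xi)|^2dt\,d\xi.
\]
Fix $A:=\la^{-\iota}$. For $\tau=1,4,16,\dots\le u$, let $E_\tau$ be the set of $t$ for which $X$ has diameter larger than $A\sqrt\tau$ on $[t,t+\tau]\cap I$. Markov's inequality with a high moment gives $|E_\tau|\prec\la^3u$. There are at most $2/\la$ values of $\tau$, so $\sum_\tau|E_\tau|\prec\la^2u$.

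Let $\frac12<A\sqrt\tau|\xi|\le1$ and $t\notin E_\tau$. In the integral defining $h_{t+\tau}-e^{-\Omega\tau}h_t$ the phases vary by at most one radian. Therefore $|h_{t+\tau}|+|h_t|\ge c\int_t^{t+\tau}\theta_sds$. If $|E_\tau|\le\frac12\capa I$, integration over $t$ and the Cauchy--Schwarz inequality give
\[
\int|h_t(\xi)|^2dt\ge c\tau^2(\capa I)^2/u.
\]
The annuli for different $\tau$ are disjoint, and each contributes at least $cA^{-4}(\capa I)^2/u$ to $\mathcal I$. Consequently
\[
\capa I\le\frac{CA^4u}{\ep\log u}+2\sum_\tau|E_\tau|.
\]
Together with $\capa I\le u$, this proves the lemma. \qed
\medskip

\noindent{\bf Proof of Lemma~\ref{L:fine}.}
Negative times are replaced by $0$ below.

(i) By \eqref{K2}, for $u\ge\la^3n$,
\[
\theta^{t-u}_t-\theta^{t-2u}_t=K_{t-u,t}(1-\theta^{t-2u}_{t-u})\le Cu^{-1}\theta^{t-u}_t\,\ep\capa[t-2u,t-u]=\theta^{t-u}_tO_\prec(\la).
\]
Sum this over $O(\log(1/\la))$ dyadic values of $u$.

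We note a consequence. By (i) and \eqref{crude}, for $s-m\ge\la^3n$ the particles with $t_i\le m$ kick at rate
\begin{equation}\label{oldrate}
\varrho_s\le\kappa\bar\theta^m_s\big(1-\bar\theta^0_s/\bar\theta^m_s+|\varphi^m_s|\big)=\bar\theta^m_sO_\prec(\la).
\end{equation}
This holds under $\P$, where $\varrho=\Lambda^m-\Lambda^0$, and under $\P^m$, where $\varrho=\kappa\bar\theta^m(1-\Lambda^0/\Lambda^m)$.

(ii) Let $u\ge n^{1/8}$. Split the stochastic convolution $P_uD_m$ into dyadic lags $\sigma\ge u$, as for \eqref{Dnoise}. In the piece with lag $\sigma$, call a kick at time $s$ \emph{repeated} if the same particle has kicked in $(s-\la^3\sigma,s)$.

The other kicks have rate $\Lambda^{s-\la^3\sigma}_s$. By \eqref{holder}, applied on intervals of length $\la^3\sigma$, its integral over the piece is $O_\prec(\alpha\sigma)$. For a repeated kick, $|X_s-x_i|$ is at most the diameter of $X$ on $[s-\la^3\sigma,s]$. So \eqref{K3} and the gradient bound for $p_t$ give, uniformly in $i$,
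\[
|P_{\sigma/8}(\one_{X_s}-\pi_{i,s})|_1\prec\la^{3/2}.
\]
By \eqref{mart2}, the piece has supremum $O_\prec(\ep\sigma^{-1}\sqrt{\alpha\sigma+\la^3\sigma})$. Hence $|P_uD_m|_\infty\prec\sqrt{\ep\la/u}$.

By \eqref{crude}, the scales below $n^{1/8}$ contribute $O_\prec(\ep n^{-\gamma/8})$ to $B_T(m)$ when $T\ge n^{1/4}$. As $n^{-\gamma/8}\le\la$, the bound on $B$ follows.

Now let $u\ge n^{1/4}$ and apply Lemma~\ref{L:split} under $\P^m$, where $\varrho\le2\bar\theta^m$. The term $U'$ is controlled by $B_u(m)$. For $|J|\le u$, Lemma~\ref{L:cap} gives
\begin{equation}\label{capJ}
1+\capa J\prec\alpha\jb u^{1/2}\jb{|J|}^{1/2},
\end{equation}
so $A\prec\alpha$. By \eqref{crude} and \eqref{holder}, $\int_m^{m+u}\bar\theta^m_sf^m_sds\prec\la\sqrt u$. Hence $|U'''/\theta^m|_\infty\prec\ep\la/\sqrt u$. This proves (ii).

(iii) The last bound makes $U'''$ negligible. By \eqref{oldrate}, $\int_m^n\varrho_sds\prec\la\alpha n$. Taking the geometric mean with \eqref{capJ}, we may use $A\prec\alpha(\la n/u)^{1/2}\le\alpha\la^{1/3}$. This handles $U''$.

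For $U'$, let $\tau:=\la^{1/3}u$, $t':=t-\tau$ and $\Gamma:=P_{u-\tau}D_m$. By Duhamel's formula, Lemma~\ref{L:split}, \eqref{crude} and \eqref{holder},
\[
|U'_{t'}-\Gamma|_1\le\ep\int_m^{t'}|U'_s(X_s)|ds\prec\ep\la\sqrt u.
\]
Hence \eqref{K2}, \eqref{K3} and (ii) give
\[
|U'_t/\theta^{t'}_t-P_\tau\Gamma|_\infty\le C\tau^{-1}|U'_{t'}-\Gamma|_1+C\sqrt\tau\,|\nabla\Gamma|_\infty\prec\la^{1/6}\sqrt{\ep\la/u}.
\]
By (i) and \eqref{K1}, $|\theta^{t'}_t/\theta^m_t-1|_\infty\prec\la$. This bounds the first term in (iii).

The second term is the convolution of the last martingale in \eqref{eqD}. Distinguish repeated kicks as in (ii), with $\sigma=n$. After smoothing for a time $u/2$, their jumps have $\ell^1$ norm $O_\prec(\ep\sqrt{\la^3n/u})$. By \eqref{oldrate}, the rate of the other jumps has integral $O_\prec(\la\alpha n)$. So \eqref{mart2} gives the bound $\ep u^{-1}\sqrt{\la\alpha n}\le\la^{1/3}\sqrt{\ep\la/u}$. \qed
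\medskip

\noindent{\bf Proof of Lemma~\ref{L:gauss}.}
(i) Let $\tau:=\la^3n$, $j:=\lceil2\log(1/\la)\rceil$ and $u:=j\tau$. Over an interval of length at most $2u$, the increments of $X/\sqrt n$ and of $M^m/\nu$ are $O_\prec(\sqrt\la)$. So we may assume $t-s>2u$.

Couple the process after $s$ with a copy started at time $0$ by making up to $j$ successive attempts of Lemma~\ref{L:couple}, at scale $\tau$ and with $\delta=1/2$. By Lemma~\ref{L:fine}(ii), there is a success with probability $1-O(\la)$. By \eqref{crude} and \eqref{holder}, the expected cost \eqref{pinsker} of extending it is $O_\prec(\ep\sqrt\alpha)$. So the copies agree on $[u,t-s]$ except with probability $O_\prec(\sqrt\la)$.

Put $m:=s+u$. On the event of agreement, the increments of $X$ and $M^m$ after $m$ coincide with their counterparts in the copy. Moreover,
\[
dM^m-dM=(dZ^m-dZ^0-\varrho\,dt)+U^m_t(X_t)\,dt.
\]
By \eqref{oldrate}, \eqref{crude} and \eqref{holder}, both terms have integral $O_\prec(\sqrt\la\,\nu)$ over $[m+\tau,t]$. The same holds for the copy. So the two increments of $V$ differ by $O_\prec(\sqrt\la)$ on the event of agreement. Its complement contributes $O_\prec(\la^{1/4})$ in $L^2$, because $V\prec1$.

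(ii) Let $k:=\lceil\la^{-1/10}\rceil$, and note that $V_{n/k}\prec k^{-1/2}$. By repeated use of (i), $V_t$ is within $L^2$ distance $O_\prec(\la^{1/20})$ of a sum of $\lfloor kt/n\rfloor$ independent copies of $V_{n/k}$. The mean and covariance of $V_t$ are therefore linear in $t$ up to $O_\prec(\la^{1/20})$, and they agree with those of $\hat V_t$ to this accuracy.

By Lindeberg's replacement argument, the expectations of a test function with three bounded derivatives at $V_t$ and at $\hat V_t$ differ by $O_\prec(\la^{1/20})$. Mollifying Lipschitz functions bounds the $L^1$ Wasserstein distance by $O_\prec(\la^{1/60})$. Since both vectors are $O_\prec(1)$, interpolation bounds the $L^2$ distance by $O_\prec(\la^{1/120})$. Apply this and (i) to the successive increments between the given times. \qed

\section{The effect of a restart}\label{S:restart}

The flow \eqref{ansatz} will come from comparing $\P$ with the law restarted at a uniformly chosen time. Averaging over this time removes the small scales from the likelihood ratio. On the remaining scales the ratio is close to one, and its first order term is a double stochastic integral, which we evaluate by Lemma~\ref{L:gauss}. For $j=1,2$ put
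\[
R_j:=\frac2n\int_0^n(\E-\E^m)\big[(X^1_n/\sqrt n)^j\big]dm,\qquad
g:=\frac{\ep\kappa\mu^2}{2\sqrt2\,\pi(1+\Sigma)^{3/2}}.
\]

\begin{prop}\label{P:loop}
Assume \eqref{H}. Then $R_1,R_2\prec\la$. There is an absolute $c_1\in(0,1/2)$ such that, for large $n$,
\[
|R_1+g\omega|+|R_2-2g|\prec\la^{1+c_1}+\la\omega^2.
\]
\end{prop}

\subsection{Linearization of the likelihood ratio}

Let $m_+:=(m+\la^3n)\wedge n$ and $I_m:=\int_{m_+}^n\varphi^m_tdM^m_t$. For large $n$, Lemma~\ref{L:fine}(ii) and \eqref{holder} show that the predictable bracket of this $\P^m$-martingale is $O_\prec(\la^2)$, and that $I_m\prec\la$.

\begin{lem}\label{L:linear}
For large $n$ and $\F_n$-measurable $G$ with $|G|\le1$,
\[
\frac1n\int_0^n(\E-\E^m)[G]\,dm=\frac1n\int_0^n\E^m[GI_m]\,dm+O(\la^{3/2}).
\]
\end{lem}

\begin{proof}
Let $L^m_t$ be the density of $\P^m$ with respect to $\P$ on $\F_t$. Then
\begin{equation}\label{twoterms}
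(\E-\E^m)[G]=\E[G(1-L^m_{m_+})]+\E^m[G(L^m_{m_+}/L^m_n-1)].
\end{equation}
The ratio $L^m_{m_+}/L^m_n$ is the stochastic exponential of $I_m$. Stop it when the bracket reaches $y:=\la^{3/2}$, which has $\P^m$-probability at most $\la^4$. The stopped exponential differs from one plus the stopped martingale by at most $(e^y-1-y)^{1/2}\le y$ in $L^2$. Removing the stopping costs $O(\la^2)$ in $L^1$. So the second term in \eqref{twoterms} is $\E^m[GI_m]+O(\la^{3/2})$.

We turn to the first term. Under $\P$, the martingale $\int dL^m/L^m$ has bracket $\int(\chi^m_t)^2dt$, where
\[
(\chi^m)^2:=(r^m-1)^2\Lambda^m=\kappa\bar\theta^m(\varphi^m)^2r^m.
\]
Under $\P^m$, Lemmas~\ref{L:r} and \ref{L:fine}(ii), together with \eqref{crude} and \eqref{holder} on dyadic intervals, give
\[
\int_m^n(1+r^m)(\chi^m)^2\prec\ep,\qquad
\int_{m+n^{1/4}}^n(\chi^m)^2\prec\la^2\log n\le\la,\qquad
\E^m\!\int_{m+\sqrt n}^n(\chi^m)^4\le Cn^{-1/2}.
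\]
Since $\log r\le r-1$, we also have
\[
\sup_{t\le n}\log L^m_t\le\sup_{t\le n}\int_m^t(r^m-1)dM^m+\int_m^n(\chi^m)^2\prec\sqrt\ep\le\sqrt\la\,\log n.
\]
Let $\zeta_m$ be the first time $t$ at which one of the following holds:
\[
L^m_t\ge n^{1/20},\quad\int_m^t(\chi^m)^2\ge n^{1/10},\quad\int_{m+n^{1/4}}^t(\chi^m)^2\ge1,\quad\int_{m+\sqrt n}^t(\chi^m)^4\ge n^{-9/20}.
\]
The preceding bounds show that $\P^m(\zeta_m<m_+)\le\la^2$. So $\hat L^m:=L^m_{m_+\wedge\zeta_m}$ satisfies $\E|\hat L^m-L^m_{m_+}|\le2\la^2$. By Lemma~\ref{L:r}, $\hat L^m\le n^{1/10}$.

Let $m<m'$. In all cases $\E[\hat L^m\hat L^{m'}]\le n^{1/10}$. If $m'-m>\la^3n$, the martingale property gives $\E[\hat L^m\hat L^{m'}]=1$. If $m'-m\ge\sqrt n$, split the next integral at $m'+n^{1/4}$ and use H\"older's inequality:
\[
\int_{m'}^{\zeta_m\wedge\zeta_{m'}\wedge n}\chi^m\chi^{m'}\le n^{1/20}n^{1/16}n^{-9/80}+1=2.
\]
The product of the two stopped martingales and of $\exp(-\int\chi^m\chi^{m'})$ is a supermartingale. So $\E[\hat L^m\hat L^{m'}]\le e^2$ in this case. Altogether,
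\[
\E\Big(\frac1n\int_0^n\hat L^mdm-1\Big)^2\le C\la^3+2n^{-2/5}\le C\la^3.
\]
Hence the first term in \eqref{twoterms} has average $O(\la^{3/2})$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:loop}}

Let $F(y):=(y/\sqrt n)^j$. Then $F(X^1_n)\prec1$ under $\P$ and $\P^m$. If $n$ is not large, then $\la\ge\ep/2$. By Pinsker's inequality and \eqref{crude}, the two laws are then at total variation distance at most $C\ep\sqrt{\log\jb n}\prec\la$ on $\F_n$, so $R_j\prec\la$.

Let $n$ be large. Truncating $F(X^1_n)$ at $\la^{-\iota}$ and applying Lemma~\ref{L:linear}, we get
\[
R_j=\frac2n\int_0^n\E^m[F(X^1_n)I_m]\,dm+O_\prec(\la^{3/2}).
\]
In particular $R_j\prec\la$. Put $\delta:=\la^{c_0/20}$ and $k:=\lceil\la^{-c_0/4}\rceil$. The values $m>(1-\delta)n$ contribute $O_\prec(\delta\la)$. Fix $m\le(1-\delta)n$.

Let $I'$ be the part of $I_m$ over $[m_+,m+\delta n]$. It is centred given $\F_m$. By \eqref{restart} and Lemma~\ref{L:gauss}(i), there is $\tilde X$ independent of $\F_{m+\delta n}$ with
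\[
\|X^1_n-X^1_m-\tilde X\|_2\prec\sqrt n(\sqrt\delta+\la^{1/5}).
\]
Since $\E^m[F(X^1_m+\tilde X)I']=0$, the contribution of $I'$ is $O_\prec(\la\sqrt\delta)$.

Divide each of $[0,m]$ and $[m+\delta n,n]$ into $k$ equal intervals, with left endpoints $s_i$ and $t_l$. Let $\Delta_i$ and $\Delta'_l$ denote increments over these intervals. Let $\mathfrak p_u$ be the centred Gaussian density on $\R^2$ with covariance $u\,{\rm Id}$. For $t\in[t_l,t_{l+1}]$ we claim that
\begin{equation}\label{discrete}
\varphi^m_t=\frac\ep\kappa\sum_i\mathfrak p_{t_l-s_i}(X_{t_l}-X_{s_i})\Delta_iM+O_\prec\Big(\delta^{-3/2}(\la^{1/6}+k^{-1/2})\sqrt{\ep\la/n}\Big).
\end{equation}
To see this, use Lemma~\ref{L:fine}(iii) to replace $\kappa\varphi^m_t$ by $P_{t-m}D_m(X_t)$. Replace $(t,X_t)$ by $(t_l,X_{t_l})$, using Lemma~\ref{L:fine}(ii) and the derivative bounds for $P_u$. Then use the second half of Lemma~\ref{L:fine}(iii). In the resulting integral, replace $(s,X_s)$ by $(s_i,X_{s_i})$. The jumps of the error have the form $P_{\delta n/2}H$ with $|H|_1\prec\ep(\delta k)^{-1/2}$, so \eqref{mart2} controls it uniformly in space. Finally $|p_u-\mathfrak p_u|\le Cu^{-3/2}$. This proves \eqref{discrete}.

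Integrate \eqref{discrete} against $M^m$, using \eqref{holder} and $\nu\sqrt{\ep\la/n}=\la$. Up to an error $O_\prec(\la\sqrt\delta)$, we find that $\E^m[F(X^1_n)I_m]$ equals
\[
\frac\ep\kappa\sum_{i,l}\E^m\big[F(X^1_n)\,\mathfrak p_{t_l-s_i}(X_{t_l}-X_{s_i})\,\Delta_iM\,\Delta'_lM^m\big].
\]
Each summand involves a bounded number of times in each of the two independent records. By Lemma~\ref{L:gauss}(ii) we may replace them by $(\hat X,\hat M)$, at a total cost $O_\prec(k^2\delta^{-3/2}\la^{1+c_0})$.

The increments $\Delta_i\hat M$ and $\Delta'_l\hat M$ are independent. Both are correlated with $\hat X^1_n$, and only the first is correlated with $\hat X_{t_l}-\hat X_{s_i}$. With $u:=t_l-s_i$, Gaussian integration by parts turns the expectation into
\[
(\kappa\mu)^2(s_{i+1}-s_i)(t_{l+1}-t_l)\,\mathcal K_j(u),\qquad
\mathcal K_j(u):=\E\big[\big(F''(\hat X^1_n)\mathfrak p_u+F'(\hat X^1_n)\partial_1\mathfrak p_u\big)(\hat X_u)\big].
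\]
Let $\mathfrak q_u$ be the centred Gaussian density with covariance $u\,{\rm diag}(1+\Sigma,2)$. Evaluating it and its derivatives at $u\bar ve_1$, we have
\[
\mathcal K_1(u)=n^{-1/2}\partial_1\mathfrak q_u,\qquad
\mathcal K_2(u)=\frac2n\big(\mathfrak q_u+n\bar v\,\partial_1\mathfrak q_u+\Sigma u\,\partial_1^2\mathfrak q_u\big).
\]
Since $\ep\kappa\mu^2\mathfrak q_u(0)/(1+\Sigma)=g/u$, it follows that
\[
\ep\kappa\mu^2\mathcal K_1(u)=\frac{-g\omega+O_\prec(\la\omega^2)}{nu},\qquad
\ep\kappa\mu^2\mathcal K_2(u)=\frac{2g+O_\prec(\la\omega^2)}{nu}.
\]
It remains to sum over $i,l$ and integrate over $m$. Up to an error $O(\sqrt\delta+\delta^{-2}/k)$, the resulting factor is
\[
\frac2{n^2}\iiint_{0<s<m<t<n}\frac{ds\,dm\,dt}{t-s}=1.
\]
All errors are $O_\prec(\la^{1+c_0/40}+\la\omega^2)$, so we can take $c_1=c_0/40$. \qed

\section{Proofs of Theorems~\ref{T:response} and \ref{T:fluct}}\label{S:flow}

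We now let the horizon vary, and write $\ell=\log n$ and $'=d/d\ell$. The rescaled drift $\omega$ is the unstable direction of the flow. As long as it stays small, $(\Sigma,\mu)$ follows \eqref{ansatz}. Once it leaves a small window, the current value of $\bar v$ determines the speed.

\subsection{The flow of the effective parameters}

By \eqref{restart} and \eqref{effective}, we have the exact relations
\begin{gather}
a(n)=n\bar v+\tfrac12\sqrt nR_1,\qquad\bar v'=\frac{R_1}{\sqrt n},\qquad\omega'=\frac\omega2+R_1,\qquad\mu'=\frac{\partial_\kappa R_1}{\sqrt n},\label{exact1}\\
\frac{\Var X^1_n}n=\Sigma+\frac{\Sigma'}2,\qquad
\Sigma'=R_2+\frac2{n^2}\int_0^n\big[(a(m)+a(n-m))^2-a(n)^2\big]dm.\label{exact2}
\end{gather}
Call $n$ \emph{controlled} if $\E(X^1_u)^2\le u\log^2(1/\la_u)$ for all $1\le u\le n$. In that case $|R_1|+|R_2|\le\la^{0.95}$ on all scales up to $n$. Integrating $\bar v'$ gives
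\begin{equation}\label{linearmean}
|a(u)-u\bar v(n)|\le C\la_u^{0.95}\sqrt u\le C\la_n^{0.95}\sqrt n\qquad(1\le u\le n).
\end{equation}
By \eqref{initial}, the last bound also holds for $u\le1$. So for controlled $n$,
\begin{equation}\label{Sigmacrude}
\Sigma'=R_2+O\big(\la^{0.95}(|\omega|+\la^{0.95})\big),\qquad\text{and in particular }|\Sigma'|\le\la^{0.9}.
\end{equation}

We also need the dependence on the density. By Cauchy's estimate, the $j$-th derivative of \eqref{likelihood} at $h=0$ is at most $C_j(1+|M_t|+\sqrt{Z^0_t})^j$ in modulus. Thus under \eqref{H}, for fixed $j$ and $i=1,2$,
\begin{equation}\label{derivs}
\partial_\kappa^j\,\E(X^1_u)^i\prec\jb u^{i/2}\nu^j.
\end{equation}
Suppose that $n$ is controlled for $\kappa=1$, and that $|h|\nu\le\la^{c_1/2}$. A continuity argument in $h$, based on \eqref{derivs}, shows that for $\kappa=1+h$
\begin{equation}\label{stable}
\E(X^1_u)^2\text{ differs from its value at $\kappa=1$ by at most }u\qquad(1\le u\le n).
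\end{equation}
Hence \eqref{H} holds for all these $\kappa$.

\begin{lem}\label{L:flow}
Let $\kappa=1$, let $n$ be controlled, and let $|\omega|\le\la^{0.9}$. If $n$ is not large, then $|\mu'|\le\sqrt\la$. If $n$ is large, then with $c_2:=c_1/3$,
\begin{equation}\label{flow}
\Sigma'=2g+O(\la^{1+c_2}),\qquad\mu'=-g\mu+O(\la^{1+c_2}\sqrt\alpha).
\end{equation}
\end{lem}

\begin{proof}
The equation for $\Sigma$ follows from \eqref{Sigmacrude} and Proposition~\ref{P:loop}. Let $|h|\le h_0:=\la^{c_1/2}/\nu$, and let $g,\mu$ denote the values at $\kappa=1$. By \eqref{derivs},
\[
\omega|_{\kappa=1+h}=\sqrt n\,\mu h+O_\prec(\la^{c_1})\prec\la^{c_1/2},\qquad g|_{\kappa=1+h}=g+O_\prec(\la^{1+c_1/2}).
\]
For large $n$, Proposition~\ref{P:loop} therefore gives
\[
\Psi(h):=R_1|_{\kappa=1+h}+g\sqrt n\,\mu h\prec\la^{1+c_1}.
\]
Let $j:=\lceil4/c_1\rceil$. By \eqref{exact1} and \eqref{derivs}, $\Psi^{(j)}\prec\nu^j$. So on $[-h_0,h_0]$ the function $\Psi$ is within $O_\prec(\la^2)$ of its Taylor polynomial of degree $j-1$. Markov's inequality for polynomials bounds the derivative of this polynomial at $0$ by $O_\prec(\la^{1+c_1}/h_0)$. By \eqref{exact1}, this is the equation for $\mu$.

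If $n$ is not large, the same argument applied to $R_1\prec\la$ gives $\mu'\prec\la^{1-c_1/2}$.
\end{proof}

\begin{lem}\label{L:escape}
Let $\kappa\in[1/2,2]$, let $n_1$ be controlled, and put $L:=\log(1/\la_{n_1})$. Suppose that $\Sigma\le3L$ on $[1,n_1]$ and that $|\omega(n_1)|\ge\la_{n_1}^{0.9}$. Then $v=\bar v(n_1)(1+O(L^{-1/2}))$.
\end{lem}

\begin{proof}
While $n\ge n_1$ is controlled, \eqref{exact1} gives $|\omega|'\ge|\omega|/4$. Integrating $\bar v'/\bar v=R_1/\omega$ then yields $\bar v(n)=\bar v(n_1)(1+O(\la_{n_1}^{0.05}))$.

A controlled scale has $|\omega|\le2\log(1/\la)$. So there is a last controlled scale $n_2$, and $\log(n_2/n_1)\le CL$. By \eqref{exact2} and \eqref{Sigmacrude}, $\Var X^1_u\le CLu$ for $1\le u\le n_2$. Together with \eqref{linearmean}, this gives $S(n_2)\le C\sqrt{Ln_2}$.

On the other hand, $\E(X^1_{n_2})^2\ge L^2n_2$, so $|a(n_2)|\ge\frac12L\sqrt{n_2}$. In particular $n_2\ge cL^2\ge t_0$. The claim follows from \eqref{vbound} and \eqref{exact1}.
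\end{proof}

\subsection{Proof of Theorem~\ref{T:fluct} and of Proposition~\ref{P:speed} (zero speed)}

Let $\kappa=1$. Let $n^*=n^*(b)\in[1,\infty]$ be the first scale with $|\omega|\ge\la^{0.9}$, and put $z:=1/(\ep\mu^2)$. We claim that for $n\le n^*$,
\begin{equation}\label{boot}
\mu\ge\sqrt{\alpha/2},\qquad\Sigma\le\log(1/\la),\qquad\E(X^1_n)^2\le n(\log(1/\la)+1).
\end{equation}
By \eqref{initial}, at $n=1$ we have $\mu=1+O(\ep)$ and $\Sigma=2+b+O(\ep)$, and \eqref{boot} holds. By continuity, it suffices to prove \eqref{boot} on an interval $[1,n]\subset[1,n^*]$ which is controlled and on which $\mu\ge\sqrt\alpha/2$ and $\Sigma\le2\log(1/\la)$.

Up to the scale $n_0$, Lemma~\ref{L:flow} and \eqref{Sigmacrude} show that $\mu$ and $\Sigma$ change by $O(\ep^{1/3})$. Beyond $n_0$, \eqref{flow} and $z\le4/\la$ give
\begin{equation}\label{ode}
z'=\frac{1+O(\la^{c_2/2})}{\sqrt2\,\pi(1+\Sigma)^{3/2}},\qquad(\Sigma-\log z)'=O(\la^{1+c_2}).
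\end{equation}
Thus $0\le z'\le1$, so that $z\le2/\la$. Since $\int_0^\infty\la^{1+c_2}d\ell\le C\ep^{c_2}$, we also get $\Sigma\le5+\log(\ep z)\le\log(1/\la)$. The last bound in \eqref{boot} then follows from \eqref{exact1}, \eqref{exact2} and \eqref{Sigmacrude}. This proves the claim.

If $n^*<\infty$, then $v\ne0$ by Lemma~\ref{L:escape}. If $n^*=\infty$, then $a(n)=o(\sqrt n)$ by \eqref{exact1}. So $v=0$ if and only if $n^*=\infty$.

Let $\mathcal B_\pm$ be the set of $b\in[0,2]$ for which $n^*<\infty$ and $\pm\omega(n^*)>0$. The function $\omega$ is continuous in $(n,b)$. At $n^*$ we have $|\omega|'>0$, while $\la^{0.9}$ decreases. So $\mathcal B_+$ and $\mathcal B_-$ are disjoint and relatively open. Since $\omega(1)=1-b+O(\ep)$, they contain $0$ and $2$ respectively. Hence some $b\in(0,2)$ lies in neither set, which completes the proof of Proposition~\ref{P:speed}.

Now let $v=0$, so that \eqref{boot} and \eqref{ode} hold on all large scales. Then $\Sigma-\log z$ converges, and $c\ell(\log\ell)^{-3/2}\le z\le3\ell$ for large $\ell$. Hence $\Sigma\sim\log\ell$, and \eqref{ode} gives
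\begin{equation}\label{zasym}
z\sim\frac\ell{\sqrt2\,\pi(\log\ell)^{3/2}}.
\end{equation}
Therefore $\Sigma=\log\ell-\frac32\log\log\ell+C_*+o(1)$. As $\Sigma'\to0$, \eqref{exact2} yields \eqref{variance}.

Lemma~\ref{L:gauss}(ii) gives the convergence of finite-dimensional distributions, because $\omega\to0$ and $\Sigma\sim\log\log n$. By Lemma~\ref{L:moments} with $w=0$, we have $\|Y^*(m,u)\|_4\le C\sqrt{u\log\log n}$ for $1\le u\le n$ and $n$ sufficiently large. So for fixed $\delta,y>0$,
\[
\limsup_{n\to\infty}\P\Big(\max_{i\le1/\delta}Y^*(i\delta n,\delta n)>y\sqrt{n\log\log n}\Big)\le C\delta y^{-4}.
\]
This proves tightness of the first coordinate. The second one is a simple random walk. \qed

\subsection{Proof of Theorem~\ref{T:response}}

The density $\rho_c+h$ corresponds to $\kappa=1+\ep h$. Let $n_1:=1/(\ep h^2)$. On every scale $n\le n_1$ we have $|\ep h|\nu\le\sqrt\la$, with equality at $n_1$. By \eqref{stable} and \eqref{boot}, the scale $n_1$ is controlled for this $\kappa$, and $\Sigma\le3\log(1/\la_{n_1})$ on $[1,n_1]$.

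Let $\mu$ and $z$ denote the values at $\kappa=1$ on the scale $n_1$. By \eqref{derivs},
\[
\omega(n_1)|_{\kappa=1+\ep h}=\sqrt{n_1}\,\mu\,\ep h+O(\la^{0.9}).
\]
By \eqref{boot}, the first term on the right has modulus at least $\sqrt{\la/2}$. Lemma~\ref{L:escape} applies for small $h$ and gives
\[
v(\rho_c+h,b)\sim\mu\,\ep h=h\sqrt{\ep/z}.
\]
Insert \eqref{zasym} with $\ell=\log n_1\sim2\log(1/|h|)$ and $\ep=1/\rho_c$. This is \eqref{response}. \qed

\appendix
\section{Killed random walks and martingale inequalities}

We use the standard bounds $|p_t|_\infty\le C/\jb t$, $|\nabla p_t|_1\le C\jb t^{-1/2}$ and $|\partial_tp_t|_1\le C/\jb t$.

\begin{lem}
For small $\ep$, every path $X$ and all $m\le s\le t$,
\begin{align}
\theta^m_t&\le\theta^s_t\le\big(\jb{t-m}/\jb{t-s}\big)^{C\ep}\theta^m_t,\label{K1}\\
K_{s,t}(y,x)&\le C\jb{t-s}^{-1}\theta^s_t(x)\sum_{x'}K_{s,t}(y,x'),\label{K2}\\
\sum_yK_{s,t}(y,x)|x-y|&\le C\jb{t-s}^{1/2}\sum_yK_{s,t}(y,x).\label{K3}
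\end{align}
The bound \eqref{K3} also holds with both sums taken over $x$.
\end{lem}

\begin{proof}
Fix $s,y$ and let $k(u):=\sum_xK_{s,s+u}(y,x)$. By the Markov property at time $u/2$,
\[
-\partial_uk(u)=\ep K_{s,s+u}(y,X_{s+u})\le C\ep\,k(u/2)/\jb u.
\]
As long as $k(u/2)\le2k(u)$, this gives $-\partial_u\log k\le2C\ep/\jb u$, and hence $k(u/2)\le2^{2C\ep}k(u)<2k(u)$. By continuity the condition holds for all $u$. So
\[
k(u')\le(\jb u/\jb{u'})^{2C\ep}k(u)\qquad(u'\le u).
\]
Applying this to the time-reversed path gives \eqref{K1}.

For \eqref{K2}, drop the killing on the middle third of $[s,t]$, bound the free kernel there by $C/\jb{t-s}$, and apply the last display to the two outer thirds.

For \eqref{K3}, split the displacement over $[0,1]$ and the dyadic time intervals up to $u=t-s$. The interval starting at $2^j$ contributes at most $Ck(2^j)2^{j/2}$. The sum is at most $Ck(u)\jb u^{1/2}$. This is the version with sums over $x$, and time reversal gives the other one.
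\end{proof}

We recall two classical inequalities, see \cite{B73,LLP80}. The Burkholder--Davis--Gundy inequality bounds the $L^p$ norm of the supremum of a martingale by that of the square root of its quadratic variation. For an increasing process $A$ with $A_0=0$ and compensator $\tilde A$, in discrete or continuous time, and for $q\ge1$,
\begin{equation}\label{burk}
\|A_\infty\|_q\le C_q\big(\|\tilde A_\infty\|_q+\|\sup\nolimits_t\Delta A_t\|_q\big).
\end{equation}
Together they bound a martingale by its predictable bracket and its largest jump. We need the following version for functions on $\Z^2$.

\begin{lem}
Let $\Xi$ be a compensated sum of jumps $H\in\ell^1(\Z^2)$ over a time interval, where $H$ is a predictable function of the mark of a point process. Let $Q_q$ be the compensator of $\sum|H|_q^2$, and let $H^*_q$ be the largest value of $|H|_q$ among the jumps. For $p\ge2$ and $u\ge0$,
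\begin{align}
\big\||P_u\Xi|_\infty\big\|_p&\le C\jb u^{-1/p}\big(\|Q_p\|_{p/2}^{1/2}+\|H^*_p\|_p\big),\label{mart1}\\
\big\||P_u\Xi|_\infty\big\|_p&\le C\jb u^{-1}\big(\|Q_1\|_{p/2}^{1/2}+\|H^*_1\|_p\big).\label{mart2}
\end{align}
The same holds conditionally on the past at the start of the interval.
\end{lem}

\begin{proof}
Apply the Burkholder--Davis--Gundy inequality at each site, and then Minkowski's inequality in $\ell^{p/2}$. This gives $\||\Xi|_p\|_p\le C\|\sum|H|_p^2\|_{p/2}^{1/2}$. Now \eqref{mart1} follows from \eqref{burk} and $|P_uh|_\infty\le C\jb u^{-1/p}|h|_p$. For \eqref{mart2}, apply \eqref{mart1} to $P_{u/2}\Xi$ and use $|P_{u/2}H|_p\le C\jb u^{-1+1/p}|H|_1$.
\end{proof}

\end{document}
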